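\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{def-lem}[subsection]{Lemma-Definition}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\def\AA{{\mathbb A}}\def\CC{{\mathbb C}}\def\FF{{\mathbb F}}\def\GG{{\mathbb G}}
\def\NN{{\mathbb N}}\def\QQ{{\mathbb Q}}\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}\def\cO{{\mathcal O}}
\def\fa{{\mathfrak a}}\def\fd{{\mathfrak d}}\def\fg{{\mathfrak g}}\def\fj{{\mathfrak j}}
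\def\fl{{\mathfrak l}}\def\fn{{\mathfrak n}}\def\fo{{\mathfrak o}}\def\fr{{\mathfrak r}}

\begin{document}

\title[Representation zeta functions in unramified towers]
{Representation zeta functions of compact $p$-adic groups in unramified towers, at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The representation zeta function of a single compact $p$-adic group is known to be essentially rational by \cite{JZ} and \cite{SZ}, but much less is known about its variation in a family of groups such as $\SL_N(\cO)$. The purpose of this paper is to show that one geometric formula governs this variation under unramified extension of $\cO$. No prime is excluded: neither $2$, nor the primes which are small for the group, nor those of bad reduction.

Here is the basic example. Let $\cO_m$ be the ring of integers of the unramified extension of degree $m$ of $\QQ_p$, and put
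$$
\zeta_m(s)=\sum_\chi \chi(1)^{-s},
$$
where $\chi$ runs over the continuous irreducible complex characters of $\SL_N(\cO_m)$. Jaikin-Zapirain \cite{JZ} for odd $p$, and Stasinski and Zordan \cite{SZ} for all $p$, proved that $\zeta_m(s)$ is a finite sum of terms $n^{-s}R(p^{-s})$ with $n$ an integer and $R$ a rational function. The terms come from the subgroups of a finite quotient, whose order grows with $m$, and from their Schur multipliers. Thus these proofs do not bound the number of terms, and do not relate different values of $m$. For Igusa's zeta functions such a relation is a theorem of Meuser \cite{Me}. We prove its analogue: there are rational functions $f_j$, $R_j$ and algebraic numbers $\alpha_1,\ldots,\alpha_w$, independent of $m$, such that
$$
\zeta_m(s)=\sum_{j=1}^u f_j(p^m)^{-s/2}\,R_j(p^{-ms},\alpha_1^m,\ldots,\alpha_w^m)
$$
for all large $m$.

The case of a fixed prime is the heart of the matter, and letting the prime vary costs little more. Let $G$ be a smooth affine group scheme over the ring of integers $\fo$ of a $p$-adic field or of a number field, and suppose that its generic fiber has perfect Lie algebra. Theorem \ref{main} gives finitely many $\fo$-schemes $V_i$ and rational functions $f_i$, $W_i$ such that
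$$
\zeta_{G(\cO)}(s)=\sum_i \#V_i(\FF_q)\; f_i(q)^{-s/2}\;W_i(q,q^{-s})
$$
for all but finitely many of the finite unramified extensions $\cO$ of the completions of $\fo$, where $\FF_q$ is the residue field of $\cO$. For arbitrary smooth $G$, for instance $\GL_N$, the same holds for the generating series of the zeta functions of the finite groups $G(\cO/\pi^n)$.

Such formulas were known for principal congruence subgroups, at almost all primes, by work of Avni, Klopsch, Onn and Voll \cite{AKOV1}. The Euler factors of arithmetic groups, however, are the zeta functions of the full groups $G(\cO)$. For these, Avni \cite{Av} and then \cite{AKOV2} obtained uniform approximations, up to a bounded factor and at almost all primes. To our knowledge, exact uniform formulas were available only where the characters have been enumerated, as for $\SL_2$ with $p$ odd \cite{JZ} and in type $A_2$ away from small primes \cite{AKOV3}.

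On the way we prove a statement about finite groups which has its own interest. For any family of linear algebraic groups $H$, the squares of the character degrees of the groups $H(\FF_q)$ are the values at $q$ of finitely many rational functions (Theorem \ref{finite}). For reductive groups this is due to Lusztig \cite{Lu}. Hadas \cite{Ha} proved that the number of degrees is bounded when the characteristic is large, and our induction has the same outline as his. He uses the orbit method for the unipotent radical, which is not available in small characteristic. We replace it by an elementary description of linear characters of unipotent groups, in the spirit of Boyarchenko's geometric theory \cite{Bo}.

The main tool is integration of definable functions, uniformly in the unramified extensions of a $p$-adic field \cite{Pas2}, \cite{CL3}. To apply it we never construct the characters. Frobenius' formula expresses the values of a zeta function at even integers by counting products of commutators, as in \cite{AA} and \cite{Ha}. Once the degrees are known to lie in a finite list up to powers of $q$, finitely many such counts determine the multiplicities.

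Two further ingredients produce this list. The first is a partition of the dual of the Lie algebra into cosets of lattices, which we call balls. It is a variant of Howe's Kirillov theory \cite{Ho}, coarse enough to work in the same way for all $p$. It attaches to each ball a central extension of a finite group. As in \cite{JZ} and \cite{SZ}, one has to control the class of this extension, but here the finite group is not fixed. The second ingredient is that the class depends only on finitely many $p$-adic digits. Quantifier elimination then shows that every class already occurs at a bounded level, where Theorem \ref{finite} applies.

We obtain nothing for rings of unbounded ramification or for $\FF_q[[t]]$, and we do not bound the finite set of excluded rings. Section \ref{sec:set} recalls what we need on integrals, Sections \ref{sec:unip} and \ref{sec:fin} treat groups over finite fields, Sections \ref{sec:balls} and \ref{sec:level} contain the two ingredients just described, and Section \ref{sec:main} combines them.

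\section{The setting}\label{sec:set}

\subsection{}
Let $k$ be either a finite extension of $\QQ_p$, with ring of integers $\fo$, or a number field, with a ring of $S$-integers $\fo$. Let $\cA$ be the collection of the rings of integers $\cO$ of the finite unramified extensions of the completions $k_v$, where $v$ runs over the maximal ideals of $\fo$. For $\cO$ in $\cA$ we write $K$ for the fraction field, $\pi$ for a uniformizer, $\FF_q$ for the residue field, $p$ for its characteristic, and $e=\ord p$. Note that $e$ is bounded on $\cA$, and equals $1$ above all but finitely many $v$. By \emph{almost all} $\cO$ we mean all but finitely many, or equivalently, all those with $q$ large enough.

For a finite or profinite group $\Gamma$, write $\Irr(\Gamma)$ for the set of continuous irreducible complex characters, and $\zeta_\Gamma(s)=\sum_{\chi\in\Irr(\Gamma)}\chi(1)^{-s}$ when this is a formal Dirichlet series.

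Let $\cD$ be the subgroup of $\QQ(X)^\times$ generated by the positive rational numbers, by $X$, and by the cyclotomic polynomials. For $\cD_0\subset\cD$, write $\cD_0(q)$ for the set of values at $q$ of its elements. These values are positive.

\begin{definition}
Let $\cC$ be the ring of the functions, defined for almost all $\cO$, of the form $\sum_i r_i(q)\,\#V_i(\FF_q)$, with finitely many $r_i\in\QQ(X)$ and $\fo$-schemes $V_i$ of finite type. A family of power series in $\QQ[[T_1,\ldots,T_u]]$, indexed by $\cO$, is \emph{uniformly rational} if for almost all $\cO$ it is the quotient of a fixed polynomial over $\cC$ by a fixed finite product of factors $1-q^aT^\nu$, with $a\in\ZZ$ and $0\neq\nu\in\NN^u$.
\end{definition}

A family of subsets of $K^n\times\ZZ^u$, indexed by $\cO$, is called \emph{definable} if it is given by one first order formula. We use the ring language on $K$ with constants from $k$, the Presburger language on $\ZZ$ with a constant for $e$, and the map $\ord$. The following statement collects known results.

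\begin{prop}\label{integrals}
\begin{enumerate}
\item A definable family of subsets of $\ZZ$ has only finitely many different members.
\item Let $X\subset K^n\times\NN^u$ and $\alpha:X\to\ZZ$ be definable. Suppose that, for some $C$ and for all $\cO$ and $\nu\in\NN^u$, the fiber $X_\nu$ lies in $\pi^{-C(1+|\nu|)}\cO^n$ and $|\alpha|\leq C(1+|\nu|)$ on $X_\nu$. Then $\sum_\nu T^\nu\int_{X_\nu}q^{\alpha}\,|dx|$ is uniformly rational.
\end{enumerate}
\end{prop}

\begin{proof}
The characteristic function of the set of $\cO$ above a given $v$ lies in $\cC$. So it suffices to treat separately the rings above one $v$, and the rings of large residue characteristic. In both cases one can eliminate valued field quantifiers after adding angular component maps, with values in the rings $\cO/\pi^m$ in the first case \cite{Pas2} and in $\FF_q$ in the second \cite{Pas1}. A formula whose free variables run over $\ZZ$ then becomes a Boolean combination of sentences and Presburger formulas. This gives (1).

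By \cite[\S\S5--9]{CL3} in the first case, and by \cite{CL1} and \cite[\S9]{CL2} in the second, the integral in (2) is a finite sum of terms $\#Y\cdot\varphi(\nu,q)$. Here $Y$ is definable in the residue rings, resp.~in the residue field, and $\varphi$ is a constructible Presburger function. The series $\sum_\nu\varphi(\nu,q)T^\nu$ is rational with a denominator of the required form, by \cite[Theorem 4.4.1]{CL1}.

It remains to see that $\#Y$ lies in $\cC$. Above a fixed $v$, the ring $\cO/\pi^m$ is the ring of $\FF_q$-points of a ring scheme over $\fo/v$, by \cite{Gr}. Hence $Y$ is in both cases definable in $\FF_q$ with constants from $\fo$. By \cite{Ki}, for large $q$ it is a Boolean combination of sets $\{x\mid\exists y\ P(x,y)=0\}$, with $y$ a single variable. Where the polynomial $P(x,\cdot)$ is nonzero, the characteristic function of such a set is a fixed polynomial over $\QQ$ in the number of roots of $P(x,\cdot)$. Products of numbers of roots count points on fiber products, and we are done.
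\end{proof}

\section{Linear characters of unipotent groups}\label{sec:unip}

\subsection{}\label{ultra}
In this section $F$ is a nonprincipal ultraproduct of finite fields $\FF_{q_i}$, with $q_i\to\infty$. It is an infinite perfect field, possibly of characteristic zero. We drop the index $i$ and write $q=p^f$. Assertions which involve $p$, $f$ or $q$ are meant for all $i$ in some member of the ultrafilter. An object is \emph{internal} if it is an ultraproduct of objects attached to the $\FF_{q_i}$. Words such as ``finite'' and ``polynomial'' keep their ordinary meaning. Algebraic groups are linear and smooth. An algebraic group $H$ over $F$ spreads out over a finitely generated subring of $F$, so it gives groups $H_i$ over $\FF_{q_i}$, and $H(F)$ is the ultraproduct of the $H_i(\FF_{q_i})$.

Fix an integer $c\geq1$, with $c=1$ if $F$ has characteristic zero. Let $W$ be the ultraproduct of the rings of Witt vectors $W_c(\FF_q)$, with Frobenius $\phi$, trace $\Tr:W\to\ZZ/p^c$ and Teichm\"uller map $x\mapsto[x]$.

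\begin{definition}
A \emph{phase} on $F^n$ is a function $x\mapsto\Tr P([x_1],\ldots,[x_n])$, with $P$ a polynomial over $W$.
\end{definition}

The composition of a phase with a polynomial map over $F$ is a phase. This is clear for $c=1$. In characteristic $p$ one has $[x+y]=([x^{1/p^c}]+[y^{1/p^c}])^{p^c}$ in $W$, and the roots are removed by using $\Tr\circ\phi=\Tr$.

Every function $\FF_q^n\to W_c(\FF_q)$ has a unique \emph{expansion} $\sum a_\nu[x]^\nu$ with $\nu\in\{0,\ldots,q-1\}^n$, since this is true modulo $p$. The exponents of the functions $[x]^{p^j\nu}$, for $0\leq j<f$, are called the \emph{shifts} of $\nu$. Call $\nu$ \emph{primitive} if it is not divisible by $p$.

\begin{lem}\label{normal}
\begin{enumerate}
\item Let $P$ be a polynomial over $W$ whose nonconstant monomials have primitive exponents. If the phase $\Tr P([x])$ is constant, then so is $P$.
\item An internal function $F^n\to\ZZ/p^c$ is a phase if and only if its expansion involves only shifts of the elements of a finite subset of $\NN^n$.
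\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu,\nu'\in\NN^n$ be primitive, and suppose that $p^j\nu\equiv\nu'$ modulo $q-1$ with $0\leq j<f$. If $j\leq f/2$, then $p^j\nu=\nu'$ because $q$ is large, so that $j=0$ and $\nu=\nu'$. If $j>f/2$ one finds in the same way $p^{f-j}\nu'=\nu$, which is impossible. Hence the shifts of finitely many primitive exponents are pairwise different. As $\Tr(a[x]^\nu)=\sum_{j<f}\phi^j(a)[x]^{p^j\nu}$, this proves (1), and shows that the condition in (2) is necessary. Conversely, if a function takes values in $\ZZ/p^c$, the coefficient of $[x]^{p\nu}$ in its expansion is the image under $\phi$ of that of $[x]^\nu$. So the terms indexed by the shifts of a primitive $\nu$ add up to $\Tr(a_\nu[x]^\nu)$. The constant term is a trace as well.
\end{proof}

\begin{lem}\label{split}
Let $h:F\to\ZZ/p^c$ be internal. If $\delta h(x,y)=h(x+y)-h(x)-h(y)$ is a phase, then so is $h$.
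\end{lem}

\begin{proof}
Suppose first that $c=1$, and let $\sum a_mx^m$ be the expansion of $h$. That of $\delta h$ is
$$
-a_0+\sum_m a_m\sum_{0<j<m}\binom mj x^jy^{m-j}.
$$
If $m>0$ is not a power of $p$, one of these binomial coefficients is nonzero modulo $p$. If moreover $a_m\neq0$, then some $(j,m-j)$ is a shift of an element $(j',j'')$ of a fixed finite set, and $m$ is a shift of $j'+j''$. The powers of $p$ are shifts of $1$. So $h$ is a phase, by Lemma \ref{normal}(2).

For $c>1$, the reduction of $h$ modulo $p$ is a phase by the above. Lift it to a phase $h_1$ and write $h-h_1=ph_2$, with $h_2:F\to\ZZ/p^{c-1}$. Then $p\,\delta h_2$ is a phase, hence so is $\delta h_2$ by Lemma \ref{normal}(2). We conclude by induction on $c$.
\end{proof}

\begin{prop}\label{closed}
Let $Z$ and $B$ be connected unipotent groups over $F$, and let $\lambda:Z(F)\to\CC^\times$ be an internal linear character. Let $Y$ be an affine variety over $F$, and $u:Y\times B\to Z$ a morphism with $u(y,1)=1$. Then
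$$
\{y\in Y(F)\mid \lambda(u(y,b))=1\mbox{ for all }b\in B(F)\}
$$
is Zariski closed in $Y(F)$.
\end{prop}

\begin{proof}
We may choose $c$ as in \ref{ultra} such that $p^c$ kills $Z(F)$, and view $\lambda$ as a map to $\ZZ/p^c$. Since $F$ is perfect, $Z$ and $B$ are split, and so they are affine spaces as varieties.

We claim that $\lambda$ is a phase. If $Z\neq1$, there are a connected normal subgroup $Z_0$ with $Z/Z_0\simeq\GG_a$ and a section $\sigma:\GG_a\to Z$ which is a morphism of varieties. By induction on the dimension, $\lambda$ is a phase on $Z_0(F)$. The morphism $(x,y)\mapsto\sigma(x+y)\sigma(y)^{-1}\sigma(x)^{-1}$ has values in $Z_0$, so $\delta(\lambda\circ\sigma)$ is a phase. By Lemma \ref{split}, so is $\lambda\circ\sigma$. As $Z=Z_0\cdot\sigma(\GG_a)$, the claim follows.

Embed $Y$ in $\AA^m$ and extend $u$ to a polynomial map. Then $\lambda(u(y,b))=\Tr\sum_\nu P_\nu([y])[b]^\nu$ for some polynomials $P_\nu$ over $W$. By Lemma \ref{normal}(1), this is independent of $b$ if and only if
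$$
\sum_{j\geq0}\phi^{-j}\bigl(P_{p^j\nu}([y])\bigr)=0
$$
for all primitive $\nu$. In characteristic zero only $j=0$ occurs. In characteristic $p$, apply a large power of $\phi$ and take Witt components. In both cases one gets polynomial equations in $y$.
\end{proof}

\section{Algebraic groups over finite fields}\label{sec:fin}

\begin{theorem}\label{finite}
Let $H$ be a smooth affine group scheme over a scheme $Y$ of finite type over $\ZZ$. There is a finite set $\cD_0\subset\cD$ such that, for every finite field $\FF_q$, every $y\in Y(\FF_q)$ and every $\chi\in\Irr(H_y(\FF_q))$, the numbers $\#H_y(\FF_q)$ and $\chi(1)^2$ lie in $\cD_0(q)$.
\end{theorem}

The square cannot be omitted. For the group law $(x,y)(x',y')=(x+x',y+y'+xx'^p)$ on $\AA^2$, and for $q$ an odd power of $p$, there are characters of degree $\sqrt{q/p}$.

\begin{proof}
The set $\cD$ is countable and contains the positive integers. If the theorem fails, we can therefore find a sequence of counterexamples, with $q_i\to\infty$, whose $i$-th term avoids the first $i$ elements of $\cD$. So it suffices to prove the following, with $F$ as in \ref{ultra}: if $H$ is an algebraic group over $F$ and $\chi$ an internal irreducible character of $H(F)$, then $\#H(F)$ and $\chi(1)^2$ lie in $\cD(q)$.

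For $\#H(F)$ this follows from Lang's theorem and the order formula for reductive groups. For $\chi(1)$, when $H$ is connected reductive, it follows from the Jordan decomposition of characters and the degrees of unipotent characters, see \cite{Lu} and \cite[Chapters 2 and 4]{GM}. Indeed, for a given root datum with an automorphism of finite order, these give finitely many degree polynomials, all in $\cD$. We also note that passing from a character to a constituent of its restriction to an internal subgroup of finite index changes the degree by an ordinary rational factor. This is Clifford's theorem, applied to the normal core of the subgroup.

We argue by induction on $\dim H$, and we may suppose that $H$ is connected. Recall that the $F$-points of a connected group are Zariski dense. Let $U$ be the unipotent radical of $H$, and let $H(F)$ act in a representation with character $\chi$. Call $Z$ \emph{admissible} if it is a closed connected $F$-subgroup of $U$ which is normal in $H$.

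\emph{Step 1.} Let $Z$ be admissible and suppose that $Z(F)$ acts by commuting operators. Let $\lambda$ be a linear character of $Z(F)$ contained in $\chi$. By Proposition \ref{closed}, applied to the commutator map $H\times Z\to Z$, the stabilizer of $\lambda$ in $H(F)$ is $H_1(F)$, with $H_1$ its Zariski closure. By Clifford theory, $\chi$ is induced from $H_1(F)$. If $H_1\neq H$, we are done by induction. Otherwise $Z(F)$ acts by scalars. Hence we may suppose:
\begin{itemize}
\item[$(*)$] if $Z$ is admissible and $Z(F)$ acts by commuting operators, then it acts by scalars.
\end{itemize}

\emph{Step 2.} Let $Z$ be maximal among the admissible subgroups such that $Z(F)$ acts by scalars, say through $\lambda$. Let $B$ be admissible, with $[B,U]\subset Z\subset B$. The elements of $U(F)$ whose action commutes with that of $B(F)$ form the subgroup
$$
C_B=\{u\in U(F)\mid\lambda([b,u])=1\mbox{ for all }b\in B(F)\},
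$$
which is closed by Proposition \ref{closed}. It contains $Z(F)$. It contains the commutators of $U(F)$, because $u\mapsto\lambda([b,u])$ is a homomorphism. By density it contains all $F$-points of $Z\cdot[U,U]$.

Suppose that $[U,U]\not\subset Z$. Take $B=Z\cdot U'$, with $U'$ the last term of the descending central series of $U$ not contained in $Z$. Then $B\subset Z\cdot[U,U]$, so that $B(F)\subset C_B$. By $(*)$, this contradicts the maximality of $Z$. Hence $[U,U]\subset Z$, and we can take $B=U$. The identity component of the closure of $C_U$ is admissible and contains $Z$, so by $(*)$ it equals $Z$. Thus $C_U/Z(F)$ is finite.

Let $\theta$ be an irreducible constituent of the restriction of $\chi$ to $U(F)$. The elements which act by scalars in $\theta$ are those of $C_U$, and $U(F)/C_U$ is abelian. By \cite[2.30, 2.31]{Is}, the character $\theta$ vanishes outside $C_U$ and
$$
\theta(1)^2=[U(F):C_U]\in\cD(q).
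$$
In particular $\theta$ is determined by an extension of $\lambda$ to $C_U$. There are finitely many of these, so the stabilizer $I$ of $\theta$ has finite index in $H(F)$.

\emph{Step 3.} Put $R=H/U$. The group $Q=I/U(F)$ has finite index in $R(F)$. Let $\widetilde R$ be the simply connected cover of the derived group of $R$. For large $q$, the group $\widetilde R(\FF_q)$ is a product of quasi-simple groups whose simple quotients have order at least $q$, and its Schur multiplier is trivial \cite{St}. Hence $\widetilde R(F)$ has no proper internal subgroup of finite index, and it maps into $Q$. The kernel of this map and the index of its image are prime to $p$. It follows that $H^2(Q,\CC^\times)$ has order prime to $p$. The obstruction to extending $\theta$ to $I$ lies in this group, and is killed by a power of $p$ because $U(\FF_q)$ is a $p$-group. So $\theta$ extends, and by \cite[6.11, 6.17]{Is}
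$$
\chi(1)=[H(F):I]\,\theta(1)\,\rho(1)
$$
for some internal irreducible character $\rho$ of $Q$. By the reductive case, $\rho(1)$ lies in $\cD(q)$.
\end{proof}

\begin{cor}\label{rings}
Let $G$ be a smooth affine group scheme over $\fo$ and let $n\geq1$. There is a finite set $\cD_0\subset\cD$ such that, for all $\cO$ in $\cA$, the order and the squares of the character degrees of $G(\cO/\pi^n)$ lie in $\cD_0(q)$.
\end{cor}

\begin{proof}
Above a fixed $v$, apply Theorem \ref{finite} to the Greenberg transform of $G$, whose group of $\FF_q$-points is $G(\cO/\pi^n)$.

For large $p$ we argue as in \cite{Ha}. Theorem \ref{finite}, applied to a jet scheme of $G$, gives a set $\cD_0$ for the groups $G(\FF_q[\varepsilon]/\varepsilon^n)$. Put $P(x)=\prod_{f\in\cD_0}(x-f(q)^{-1})$. For a finite group $E$ and $g\geq1$, Frobenius' formula says that the equation $[x_1,y_1]\cdots[x_g,y_g]=z$ has
\begin{equation}\label{frob}
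(\#E)^{2g-1}\sum_{\chi\in\Irr(E)}\overline{\chi(z)}\,\chi(1)^{1-2g}
\end{equation}
solutions in $E$. So, for $E=G(A)$, the sum $\sum_\chi P(\chi(1)^{-2})^2$ is determined by $q$ and by the numbers of $A$-points of finitely many fixed $\fo$-schemes. For large $p$ these numbers are the same for $A=\cO/\pi^n$ and $A=\FF_q[\varepsilon]/\varepsilon^n$, by the transfer principle \cite[\S9]{CL2}. The sum vanishes for the second ring, hence for the first, and then each of its terms vanishes.
\end{proof}

\section{Balls in the dual of the Lie algebra}\label{sec:balls}

\subsection{}\label{exp}
From now on $G$ is a smooth affine group scheme over $\fo$, of relative dimension $d\geq1$, with a closed embedding in $\GL_N$. For $\cO$ in $\cA$ put
$$
\Gamma=G(\cO),\qquad \fg=\Lie(G)\otimes K,\qquad \fg_0=\fg\cap M_N(\cO),\qquad \fn=p^4\fg_0 .
$$
Lattices are $\cO$-lattices. For a lattice $L\subset\fg$, let $L^\perp$ be the lattice of the $\eta\in\fg^*$ with $\eta(L)\subset\cO$. We write $h\omega$ and $X\omega$ for the coadjoint actions of $h\in G(K)$ and $X\in\fg$ on $\omega\in\fg^*$. Fix a character $\psi$ of $K/\cO$ which is nontrivial on $\pi^{-1}\cO/\cO$.

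We use the following standard facts, cf.~\cite{DDMS}. Consider a closed embedding of $G_K$ in some $\GL(V)$, a lattice $\Lambda\subset V$, and $\fl=\fg\cap\End\Lambda$. For every nonzero ideal $\fa\subset p^2\cO$, the maps $\exp$ and $\log$ are inverse isometries between $\fa\fl$ and $G(K)\cap(1+\fa\End\Lambda)$. If $\fj\subset p^2\fl$ is a lattice with $[\fj,\fj]\subset p^2\fj$, then $\exp\fj$ is a group, $\exp$ preserves the Haar measures of total mass one, and
\begin{equation}\label{bch}
\log(\exp X\exp Y)-X-Y\in p^{-1}[\fj,\fj]\qquad\mbox{for }X,Y\in\fj .
\end{equation}
Indeed, $p^{m-1}$ clears the denominators at $p$ in degree $m$ of the Hausdorff series.

For $\omega\in\fg^*$ define the lattices
\begin{gather*}
\fr_\omega=\{X\in\fn\mid X\omega\in\fn^\perp\},\qquad
L_\omega=\sum_{i\geq0}\,(\pi^i\fn\cap\pi^{-i}\fr_\omega),\\
L^+_\omega=\{X\in\fn\mid X\omega\in L_\omega^\perp\}.
\end{gather*}
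Thus $L_\omega$ lies halfway between $\fn$ and $\fr_\omega$.

\begin{lem}\label{mid}
The lattice $L=L_\omega$ depends only on $\omega$ modulo $p^{-1}\fn^\perp$. Moreover
$$
[L,L]\subset p^4L,\qquad \omega([L,L])\subset\cO,\qquad pL_\omega^+\subset L,\qquad L^\perp=\fn^\perp+L_\omega^+\,\omega .
$$
\end{lem}

\begin{proof}
The elements of $\fn$ map $\fn$ into $p^4\fn$, and $\fn^\perp$ into $p^4\fn^\perp$. This gives the first assertion. Since $[X,Y]\omega=X(Y\omega)-Y(X\omega)$, it also gives $[\fr_\omega,\fr_\omega]\subset p^4\fr_\omega$. If $X$ and $Y$ lie in the summands of index $i$ and $j$ of $L$, then $p^{-4}[X,Y]$ lies in the summand of index $i+j$, and $\omega([X,Y])$ lies in $\pi^{i-j}\cO\cap\pi^{j-i}\cO\subset\cO$.

Choose a basis $X_1,\ldots,X_d$ of $\fn$ in which the alternating form $\omega([X,Y])$ is block diagonal, with blocks $(0)$ and $\left(\begin{smallmatrix}0&\beta\\-\beta&0\end{smallmatrix}\right)$, $\beta\neq0$. Put $a_i=\max(0,-\ord\beta)$ if $X_i$ belongs to a block of the second kind, and $a_i=0$ otherwise. Then $\fr_\omega$, $L$ and $L^+_\omega$ have the respective bases
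\begin{equation}\label{bases}
(\pi^{a_i}X_i)_i,\qquad(\pi^{\lceil a_i/2\rceil}X_i)_i,\qquad(\pi^{\lfloor a_i/2\rfloor}X_i)_i,
\end{equation}
and the last two assertions follow.
\end{proof}

\begin{def-lem}\label{partition}
If $\eta\in\omega+p^{-1}L_\omega^\perp$, then $L_\eta=L_\omega$. Hence the sets $\omega+p^{-1}L^\perp_\omega$ form a partition of $\fg^*$, which is stable under $\Gamma$ and under multiplication by $\cO^\times$. We call them the \emph{balls}.
\end{def-lem}

\begin{proof}
Fix a lattice $L$. We show by descending induction on $i\geq-1$ that, if $L_\omega=L$ and $\eta-\omega\in p^iL^\perp+p^{-1}\fn^\perp$, then $L_\eta=L$. For large $i$ this is the first assertion of Lemma \ref{mid}. In general, by the same lemma, there is $X\in p^iL_\omega^+$ with $\eta-\omega-X\omega\in p^{-1}\fn^\perp$. We have $X\in p^3\fg_0$ and $X\in p^{-2}L$. So $X$ maps $L$ into $p^2L$ and $L^\perp$ into $p^2L^\perp$. Thus $h=\exp X$ lies in $\Gamma$ and stabilizes $L$, whence $L_{h\omega}=L$. Since $X\omega\in p^iL^\perp$, we have
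$$
h\omega-\omega-X\omega=\sum_{m\geq2}X^{m-1}(X\omega)/m!\ \in\ p^{i+1}L^\perp .
$$
The induction hypothesis now applies to $h\omega$ and $\eta$.
\end{proof}

\subsection{}\label{data}
Let $b$ be a ball and $\omega\in b$. Put $\fj_b=pL_\omega$, so that $b=\omega+\fj_b^\perp$. By Lemma \ref{mid} and (\ref{bch}), the set $J_b=\exp\fj_b$ is a group, and
$$
\lambda_b:J_b\to K/\cO:h\mapsto\omega(\log h)
$$
is a homomorphism which depends only on $b$. The stabilizer $\Gamma_b$ of $b$ in $\Gamma$ normalizes $J_b$ and fixes $\lambda_b$.

Let $G_K$ act on $V=K^N\oplus\fg^*\oplus K$, trivially on the last summand, and put $r=\dim V$. Let $\Lambda_b\subset V$ be the lattice spanned by $\cO^N$ and $b\times\{1\}$, that is, $\Lambda_b=\cO^N\oplus\fj_b^\perp\oplus\cO\cdot(\omega,1)$. Then $\Gamma_b=G(K)\cap\GL(\Lambda_b)$. The lattice $\fl_b=\fg\cap\End\Lambda_b$ satisfies
\begin{equation}\label{sandwich}
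p^6\fl_b\subset\fj_b\subset p^2\fl_b .
\end{equation}
Indeed, an element $X$ of $\fj_b$ acts on $\cO^N$ and on $\fj_b^\perp$ by multiples of $p^5$, and $X\omega\in pL_\omega^\perp=p^2\fj_b^\perp$. Conversely, if $X\in\fl_b$, then $X\in\fg_0$ and $X\omega\in p^{-1}L_\omega^\perp$, so that $p^4X\in L^+_\omega\subset p^{-2}\fj_b$.

In particular $J_b\subset\Gamma_b$, and $H_b=\Gamma_b/J_b$ is a quotient of a subgroup of $\GL_r(\cO/p^6)$. Write $\Irr(b)$ for the set of irreducible characters of $\Gamma_b$ whose restriction to $J_b$ is a multiple of $\psi\circ\lambda_b$.

Let $\kappa(b)$ be the length of $\fn/\fj_b$. The \emph{level} $\ell(b)$ is the least $n$ with $b\subset\pi^{-n}\fg_0^\perp$. We have
\begin{equation}\label{index}
\ell(b)\geq5e,\qquad\kappa(b)\leq d\,\ell(b),\qquad[\Gamma:J_b]=\gamma\,q^{\kappa(b)},
\end{equation}
where $\gamma=\#G(\cO/p^4)=q^{d(4e-1)}\#G(\FF_q)$. If $\Lie(G_k)$ is perfect, then
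\begin{equation}\label{perfect}
\ell(b)\leq2\kappa(b)+C
\end{equation}
with $C$ independent of $\cO$ and $b$. Indeed, each $\omega\in b$ is integral on $[\fj_b,\fj_b]\supset\pi^{2\kappa(b)}p^8[\fg_0,\fg_0]$, and $\fg_0/[\fg_0,\fg_0]$ is killed by a fixed nonzero element of $\fo$.

\begin{prop}\label{induction}
The map $(b,\rho)\mapsto\Ind_{\Gamma_b}^\Gamma\rho$ gives a bijection from the set of $\Gamma$-orbits of pairs, with $b$ a ball and $\rho\in\Irr(b)$, onto $\Irr(\Gamma)$. For $n\geq5e$, the character $\Ind\rho$ factors through $G(\cO/\pi^n)$ if and only if $\ell(b)\leq n$.
\end{prop}

\begin{proof}
Let $b\ni\omega$ and $b'\ni\omega'$ be balls. The characters $\psi\circ\lambda_b$ and $\psi\circ\lambda_{b'}$ agree on $J_b\cap J_{b'}$ if and only if $\omega-\omega'$ lies in $(\fj_b\cap\fj_{b'})^\perp=\fj_b^\perp+\fj_{b'}^\perp$. This means that $b$ meets $b'$, that is, $b=b'$. By Mackey's formula, the induced characters are irreducible, and two of them are equal only if the pairs are conjugate.

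Let $\chi\in\Irr(\Gamma)$. Give $\fn$ and $\fn^\perp$ volume one, and put
$$
\widehat\chi(\eta)=\int_\fn\chi(\exp X)\,\psi(-\eta(X))\,dX .
$$
This function has compact support, and its integral over $\fg^*$ is $\chi(1)$. Its integral over a ball $b$ is the multiplicity of $\psi\circ\lambda_b$ in the restriction of $\chi$ to $J_b$. So this multiplicity is nonzero for some $b$. Then $\chi$ contains some $\rho\in\Irr(b)$, and $\chi=\Ind\rho$.

If $\ell(b)\leq n$, then $\ker\lambda_b$ contains $\exp(\pi^n\fg_0)$, which is the kernel of the surjection $\Gamma\to G(\cO/\pi^n)$, and $\chi$ is trivial on this normal subgroup. Conversely, if $\chi$ factors through $G(\cO/\pi^n)$, then $\widehat\chi$ is supported in $\pi^{-n}\fg_0^\perp$, so this lattice contains a point $\omega$ of $b$. It then contains $b=\omega+p^{-1}\fn^\perp+p^{-1}L_\omega^+\,\omega$, since $n\geq5e$.
\end{proof}

\section{Reduction to bounded level}\label{sec:level}

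\subsection{}
For $g\geq1$, let $\Omega_g(b)$ be the set of tuples in $H_b^{2g}$ with $[x_1,y_1]\cdots[x_g,y_g]=1$. If one lifts such a tuple to $\Gamma_b$, the product of the commutators lies in $J_b$, and its image under $\lambda_b$ does not depend on the lifts. This defines a map
$$
\tau_b:\Omega_g(b)\to K/\cO .
$$
Consider the Dirichlet polynomial
$$
Z_b(s)=\#H_b\sum_{\rho\in\Irr(b)}\bigl(\#H_b/\rho(1)\bigr)^s .
$$
Apply (\ref{frob}) to the finite group $\Gamma_b/\ker\lambda_b$, multiply by $\psi(\lambda_b(z))$, and sum over the elements $z$ of the central subgroup $J_b/\ker\lambda_b$. One finds
\begin{equation}\label{moments}
Z_b(2g-2)=\sum_{x\in\Omega_g(b)}\psi(\tau_b(x)).
\end{equation}

\begin{lem}\label{schur}
There is an integer $a\geq0$, independent of $\cO$ and $b$, such that $p^a$ kills the $p$-part of $H_2(H_b,\ZZ)$.
\end{lem}

\begin{proof}
This $p$-part is a quotient of $H_2(P,\ZZ)$, with $P$ a Sylow $p$-subgroup of $H_b$. Let $M\subset M_r(\cO/p^6)$ consist of the matrices which are strictly upper triangular modulo $\pi$. Then $P$ is a subquotient of $1+M$, and $M^m=0$ for $m=6er$. The $p$-th powers of the elements of $1+M^i$, and their commutators with $1+M$, lie in $1+M^{i+1}$. So $P$ has class less than $m$ and is killed by $p^m$. A Schur cover of $P$ has class at most $m$ and the same abelianization as $P$. Each factor of its descending central series is therefore killed by $p^m$. Hence $p^{m^2}$ kills the cover, and its subgroup $H_2(P,\ZZ)$.
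\end{proof}

\begin{definition}\label{frames}
From now on put $c=a+7$. A \emph{frame} of a ball $b$ consists of a point $\omega\in b$ and a basis $E_1,\ldots,E_d$ of $\fj_b$. It gives a basis of $\Lambda_b$, made of the standard basis of $\cO^N$, the basis dual to the $E_i$, and $(\omega,1)$. Thus it identifies $\Gamma_b$ with a subgroup of $\GL_r(\cO)$, and $\fl_b$ with a submodule of $M_r(\cO)$. The \emph{type} of the frame consists of the image of $\Gamma_b$ in $\GL_r(\cO/p^c)$ and the images of $E_1,\ldots,E_d$ in $M_r(\cO/p^c)$.
\end{definition}

The type determines the image of $J_b$ in $\GL_r(\cO/p^c)$, because $\exp$ is an isometry. By (\ref{sandwich}), the kernel of reduction modulo $p^c$ on $\Gamma_b$ lies in $J_b$. Hence two frames of the same type, of balls $b$ and $b'$ over the same ring $\cO$, give an identification $H_b=H_{b'}$.

\begin{prop}\label{rigid}
Under this identification one has $\tau_b=\tau_{b'}$ on $\Omega_g(b)$, for all $g$. Consequently $Z_b(s)=Z_{b'}(s)$.
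\end{prop}

\begin{proof}
Let $(\omega,(E_i))$ and $(\omega',(E'_i))$ be the two frames. Let $\Delta\subset\Gamma_b\times\Gamma_{b'}$ and $\fd\subset\fj_b\times\fj_{b'}$ consist of the pairs whose matrices are congruent modulo $p^c$. Then $\Delta$ maps onto $H_b$, with kernel $\Delta_0=\exp\fd$. The matrices of the elements of $\fj_b$ and $\fj_{b'}$ are divisible by $p^2$, so the two components of a bracket of elements of $\fd$ are congruent modulo $p^{c+2}$. Together with Lemma \ref{mid}, this gives $[\fd,\fd]\subset p^2\fd$. Consider the linear form
$$
\mu(X,X')=\omega(X)-\omega'(X').
$$

Let $(X,X')\in\fd$, with $X=\sum x_iE_i$ and $X'=\sum x_i'E'_i$. As the types agree, $\sum(x_i-x_i')E_i$ lies in $p^c\fl_b$, hence in $p^{c-6}\fj_b$ by (\ref{sandwich}). So $x_i\equiv x'_i$ modulo $p^{c-6}$. Let $(h,h')\in\Delta$. The numbers $(h\omega-\omega)(E_i)$ are entries of the last column of the matrix of $h$. So they are integral, and congruent to the $(h'\omega'-\omega')(E'_i)$ modulo $p^c$. It follows that
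$$
(h\omega-\omega)(X)\equiv(h'\omega'-\omega')(X')\mod p^{c-6}.
$$
In other words, the restriction of $\mu$ to $\fd$ is $\Delta$-invariant modulo $p^{c-6}$. For $(Y,Y')\in\fd$, the same argument gives $(Y\omega)(X)\equiv(Y'\omega')(X')$, that is, $\mu([\fd,\fd])\subset p^{c-6}\cO$. By (\ref{bch}) for $G\times G$, the map
$$
\mu\circ\log:\Delta_0\to K/p^a\cO
$$
is thus a $\Delta$-invariant homomorphism.

The quotient of $\Delta$ by its kernel is a central extension of $H_b$ by a finite $p$-group. The intersection of this $p$-group with the derived subgroup is a quotient of $H_2(H_b,\ZZ)$, so it is killed by $p^a$, by Lemma \ref{schur}. Therefore $\mu(\log z)\in\cO$ for every $z\in\Delta_0$ which is a product of commutators of $\Delta$. Lifting the tuples of $\Omega_g(b)$ to $\Delta$, we get $\tau_b=\tau_{b'}$. By (\ref{moments}), the Dirichlet polynomials $Z_b$ and $Z_{b'}$ agree at all even integers $s\geq0$, so they are equal.
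\end{proof}

\subsection{}\label{defin}
Fix a basis of $\Lie(G_k)$, and use it and its dual basis as coordinates on $\fg$ and $\fg^*$. The relation $X\in L_\omega$ is definable, by (\ref{bases}). Hence the set of all frames of all balls is a definable subset of $K^{d+d^2}$. The objects $\Gamma_b$, $\fl_b$, $\kappa(b)$ and $\ell(b)$ depend definably on the frame, and having the same type is a definable relation between frames.

\begin{prop}\label{bounded}
There is an integer $\ell_0$ such that, for every $\cO$ in $\cA$, every frame has the same type as some frame of a ball of level at most $\ell_0$.
\end{prop}

\begin{proof}
For each type, take the least level of a ball which has a frame of this type. By \ref{defin}, these integers form a definable subset of $\ZZ$. For each $\cO$ this subset is finite, since $\cO/p^c$ is finite. By Proposition \ref{integrals}(1), only finitely many subsets occur as $\cO$ varies.
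\end{proof}

\begin{cor}\label{list}
There is a finite set $\cD_1\subset\cD$ such that $(\#H_b/\rho(1))^2\in\cD_1(q)$ for all $\cO$, all balls $b$ and all $\rho\in\Irr(b)$.
\end{cor}

\begin{proof}
These numbers can be read off from $Z_b(s)$. By Propositions \ref{rigid} and \ref{bounded}, we may therefore suppose that $\ell(b)\leq\ell_0$. Then $\chi=\Ind\rho$ is an irreducible character of $G(\cO/\pi^{\ell_0})$, and $\#H_b/\rho(1)=[\Gamma:J_b]/\chi(1)$. Apply (\ref{index}) and Corollary \ref{rings}.
\end{proof}

The logarithm is not definable, but at bounded level it can be truncated.

\begin{cor}\label{taudef}
Fix $g\geq1$ and $i\in\{0,1\}$. Consider the pairs made of a frame of a ball $b$ and a tuple in $\Gamma_b^{2g}$, with image $x$ in $H_b^{2g}$. The condition that $x\in\Omega_g(b)$ and $\pi^i\tau_b(x)=0$ is definable.
\end{cor}

\begin{proof}
By Proposition \ref{rigid}, the condition is unchanged if one passes to a frame of the same type and to a tuple with the same matrices modulo $p^c$. By Proposition \ref{bounded}, it thus suffices to define it when $\ell(b)\leq\ell_0$. In that case $\pi^{\ell_0}\fg_0$ lies in $\fj_b$, and $\omega$ is integral on it. Let $z\in\GL_N(\cO)$ be the product of the commutators. The condition says that $z\equiv1$ modulo $p^2$, and that there is $X\in\fj_b$ with $\pi^i\omega(X)\in\cO$ and
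$$
X\equiv-\sum_{0<m<\ell_0}(1-z)^m/m\mod\pi^{\ell_0}M_N(\cO).
$$
\end{proof}

\section{Uniform rationality}\label{sec:main}

We first integrate the values of the $Z_b$ at even integers, and then interpolate.

\begin{prop}\label{sums}
For each $g\geq1$, the series
$$
A_g(T,t)=\sum_b Z_b(2g-2)\,T^{\kappa(b)}t^{\ell(b)},
$$
where $b$ runs over all balls, is uniformly rational. If $\Lie(G_k)$ is perfect, then $A_g(T,1)$ is well defined and uniformly rational.
\end{prop}

\begin{proof}
For $u\in\cO^\times$, the balls $b$ and $ub$ have the same groups and the same invariants $\kappa$ and $\ell$, and $\tau_{ub}=u\tau_b$. For $\tau\in K/\cO$, the average of $\psi(u\tau)$ over $u$ is $1$ if $\tau=0$, is $-1/(q-1)$ if $\tau\neq0=\pi\tau$, and is $0$ otherwise. By (\ref{moments}) we may therefore replace $Z_b(2g-2)$, in the sum, by
$$
\frac{qN_0(b)-N_1(b)}{q-1},\qquad\mbox{where }N_i(b)=\#\{x\in\Omega_g(b)\mid\pi^i\tau_b(x)=0\}.
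$$

Given a frame of $b$, consider the tuples in $M_r(\cO)^{2g}$ which are congruent modulo $p^c$ to a tuple satisfying the condition of Corollary \ref{taudef}. They form a set of volume $N_i(b)\,q^{2g(j(b)-cer^2)}$, where $j(b)$ is the length of $\fj_b/p^c\fl_b$. Indeed, $q^{j(b)}$ is the order of the image of $J_b$ modulo $p^c$. If $\fj_b$ has volume $q^{w(b)}$ in the coordinates of \ref{defin}, then $b$ has volume $q^{-w(b)}$, and the set of frames of $b$ has volume
$$
q^{(d-1)w(b)}\prod_{m=1}^d(1-q^{-m}).
$$
The functions $j$ and $w$ are definable. Integrating over the frames and the tuples, we see that $\sum_bN_i(b)T^{\kappa(b)}t^{\ell(b)}$ is, up to a factor in $\QQ(q)$, a series as in Proposition \ref{integrals}(2). The required bounds hold, since $\omega\in\pi^{-\ell(b)}\fg_0^\perp$ and $E_i\in\fg_0$, while $j$ and $w+\kappa$ are bounded. If $\Lie(G_k)$ is perfect, they hold in terms of $\kappa$ alone, by (\ref{perfect}).
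\end{proof}

\begin{theorem}[Uniform rationality]\label{main}
Let $G$ be a smooth affine group scheme over $\fo$, of positive relative dimension. There are $f_1,\ldots,f_u\in\cD$ and uniformly rational series $P_j(T,t)$ such that, for almost all $\cO$ in $\cA$,
$$
\sum_{n\geq1}\zeta_{G(\cO/\pi^n)}(s)\,t^n=\sum_{j=1}^uf_j(q)^{-s/2}\,P_j(q^{-s},t).
$$
If $\Lie(G_k)$ is perfect, there are moreover uniformly rational series $Q_j(T)$ such that, for almost all $\cO$ in $\cA$,
$$
\zeta_{G(\cO)}(s)=\sum_{j=1}^uf_j(q)^{-s/2}\,Q_j(q^{-s}).
$$
\end{theorem}

\begin{proof}
By Proposition \ref{induction}, each $\chi\in\Irr(\Gamma)$ comes from exactly $[\Gamma:\Gamma_b]$ pairs $(b,\rho)$, and $\chi(1)=[\Gamma:J_b]\,\rho(1)/\#H_b$. Put $\ell(\chi)=\ell(b)$. By (\ref{index}),
\begin{equation}\label{total}
\sum_{\chi\in\Irr(\Gamma)}\chi(1)^{-s}t^{\ell(\chi)}=\gamma^{-1-s}\sum_bZ_b(s)\,q^{-(1+s)\kappa(b)}\,t^{\ell(b)} .
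\end{equation}

Let $h_1,\ldots,h_m$ be the elements of the set $\cD_1$ of Corollary \ref{list}. For large $q$ their values at $q$ are pairwise different, and we can write uniquely $Z_b(s)=\sum_jn_j(b)\,h_j(q)^{s/2}$. Put $B_j(T,t)=\sum_bn_j(b)\,T^{\kappa(b)}t^{\ell(b)}$. Then
$$
A_g=\sum_{j=1}^mh_j(q)^{g-1}B_j\qquad\mbox{for }g=1,\ldots,m .
$$
The Vandermonde matrix $(h_j^{g-1})$ is invertible over $\QQ(X)$. So the $B_j$ are uniformly rational, by Proposition \ref{sums}, and (\ref{total}) equals
$$
\gamma^{-1-s}\sum_{j=1}^m h_j(q)^{s/2}\,B_j(q^{-1-s},t).
$$
The function $\gamma$ lies in $\cC$. By Corollary \ref{rings} it takes its values among $\gamma_1(q),\ldots,\gamma_{m'}(q)$, for finitely many different $\gamma_i\in\cD$. For large $q$, the characteristic function of the condition $\gamma=\gamma_i(q)$ is
$$
\prod_{i'\neq i}\frac{\gamma-\gamma_{i'}(q)}{\gamma_i(q)-\gamma_{i'}(q)},
$$
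which lies in $\cC$. Hence (\ref{total}) has the required shape, the $f_j$ being the functions $\gamma_i^2/h_j$. If $\Lie(G_k)$ is perfect, the same argument with $t=1$ gives the second formula.

Dividing (\ref{total}) by $1-t$ gives $\sum_{n\geq5e}\zeta_{G(\cO/\pi^n)}(s)\,t^n$, by Proposition \ref{induction}. Since $e$ is bounded and the characteristic function of each of its values lies in $\cC$, it remains to treat $\zeta_{G(\cO/\pi^n)}(s)$ for one fixed $n$. The number of $\cO/\pi^n$-points of an affine $\fo$-scheme of finite type lies in $\cC$, by Proposition \ref{integrals}(2). So does the inverse of $\#G(\cO/\pi^n)$, by the interpolation just used. By (\ref{frob}), each value $\zeta_{G(\cO/\pi^n)}(2g-2)$ therefore lies in $\cC$. Corollary \ref{rings} and the inversion of a Vandermonde matrix finish the proof.
\end{proof}

Writing out the definition of $\cC$ gives the second formula of the introduction. For $\fo=\ZZ_p$, the rationality of zeta functions over finite fields expresses each $\#V_i(\FF_{p^m})$ as an integral combination of $m$-th powers of algebraic numbers, and this gives the first. We end with two consequences.

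\begin{cor}
Let $G$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Up to multiplication by powers of $q$, the number of character degrees of $G(\cO)$ is bounded independently of $\cO$ in $\cA$.
\item If $\Lie(G_k)$ is perfect, there is a finite set of rational numbers which contains the real parts of all poles of $\zeta_{G(\cO)}(s)$, for almost all $\cO$ in $\cA$.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition \ref{induction} and Corollary \ref{list}, each degree has the form $\gamma\,q^{\kappa}h(q)^{-1/2}$ with $\kappa\in\NN$ and $h\in\cD_1$. By Theorem \ref{main}, each pole is a zero of one of finitely many factors $1-q^{i-js}$ with $j>0$.
\end{proof}

\end{document}
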